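\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Zur}{\widehat{\mathbb{Z}^{ur}_p}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\HIw}{\mathrm{H}^1_{Iw}}
\newcommand{\DdR}{\mathrm{D}_{dR}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[An isomorphism behind the epsilon conjecture]{An isomorphism of modules behind the equivariant epsilon conjecture}
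\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equivariant $\epsilon$-conjecture compares the determinant of the local Galois cohomology of a lattice $T$ with the determinant of $T$. We show that this comparison comes from a canonical isomorphism of modules, between the Iwasawa cohomology of $T$ and $T$ itself, defined over $W(\Cp^\flat)$. For the Tate module of a Lubin-Tate group over $\Zp$ and an arbitrary extension $L/K$ it is an explicit limit of resolvents of logarithms. The conjecture follows for all $L/K$ and all de Rham representations, with a formula for the unit whose existence it predicts. We also obtain an exact formula for non-abelian $\epsilon$-constants and a local proof of their existence.
\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character modulo $p^m>1$, let $\zeta=e^{2\pi i/p^m}$ and let $\tau(\chi)=\sum_a\chi(a)\zeta^a$. In Dirichlet's formula
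\[
\sum_a\chi(a)\log(1-\zeta^a)=-\tau(\chi)L(\overline{\chi},1)
\]
the Gauss sum is the factor by which a resolvent of logarithms differs from a special value. Coleman's theory \cite{Col} gives a local version. To a norm-coherent sequence of principal units $u_m\in\Qp(\mu_{p^m})$ it attaches a $\Zp$-valued measure $\mu_u$ on $\Zp^\times$ with
\begin{equation}\label{coleman}
\sum_a\chi(a)\log\sigma_a(u_m)=\tau(\chi)\int\chi^{-1}d\mu_u .
\end{equation}

The local $\epsilon$-conjectures of Fontaine, Perrin-Riou, Kato and Fukaya \cite{FK} express the compatibility of the Tamagawa number conjecture with the functional equation. They extend \eqref{coleman} to de Rham representations $V$, but only at the level of determinants. The equivariant conjecture $C^{na}_{ep}(L/K,V)$ for an extension with group $G$ says that a determinant of Bloch-Kato maps agrees with the $\epsilon$-constants up to an unspecified element of $K_1(\Zur[G])$.

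Izychev and Venjakob \cite{IV} proved it for tame $L/K$ and unramified twists of $\Qp$ and $\Qp(1)$, following Breuning \cite{Br}. Bley and Cobbe \cite{BC1,BC2} added twists of higher rank and certain weakly ramified abelian extensions. Crystalline representations along abelian towers are treated in \cite{BB,LVZ}, Tate motives in \cite{DF,ADK}, trianguline representations in \cite{Na2} and representations of rank two in \cite{Na3,RJ}.

In this paper we extend the map $u\mapsto\mu_u$ itself. For every $G_{\Qp}$-lattice $T$ we construct a natural isomorphism
\[
\Col:\ W(\Cp^\flat)\otimes_{\Zp[[\Gamma]]}\HIw(T)\ \xrightarrow{\ \cong\ }\ W(\Cp^\flat)\otimes_{\Zp}T .
\]
For the lattices of \cite{IV}, with no restriction on $L/K$, it sends a norm-coherent sequence of points $x_m$ of the Lubin-Tate group $\mathcal F$ to the limit of the resolvents
\[
\tau(\eta_m^{-1})^{-1}\sum_a\eta_m(a)^{-1}\sigma_a\log_{\mathcal F}(x_m)
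\]
for a fixed sequence of characters $\eta_m$. The determinant of $\Col$ turns out to be an invertible power series. Its constant term is exactly the quotient of a determinant of Bloch-Kato maps by a local constant. Hence $C^{na}_{ep}(L/K,V)$ holds, and the unit it predicts is this constant term. The precise statement is Theorem \ref{main}. Remark \ref{poles} shows that the passage to determinants cannot be avoided when one specialises to finite level.

The proof does not presuppose non-abelian local constants, so it proves their existence (Corollary \ref{exist}). Deligne's proof \cite{De} is global. The local approach of Langlands and Dwork, which is different from ours, has recently been completed by Ueda \cite{Ue}.

Several ideas are borrowed. The passage to the limit in Section 3 is a form of Colmez's direct image along a diffeomorphism \cite{Cz}, here the logarithm, and Section 2 refines the description of $M^{\Psi=0}$ in \cite{Cz,KPX}. Nakamura \cite{Na3} proposed to define $\epsilon$-isomorphisms by Colmez's closely related convolution. The independence of the Hodge filtration in Section 5 is modelled on \cite{Na1,IN}, and the computation with Lubin-Tate characters in Section 6 is parallel to that of \cite{MSVW}.

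\begin{flushleft}
{\sc Notation and conventions}
\end{flushleft}
The prime $p$ is arbitrary. A \emph{lattice} is a free $\Zp$-module of finite rank with a continuous action of $G_{\Qp}$. The coefficient field $E\subset\Cp$ is finite over $\Qp$, has integers $\OO$, and is enlarged when convenient. Fix a compatible system $\xi=(\xi_n)$ of primitive $p^n$-th roots of unity, and put $Z=[\xi]-1$, $t=\log[\xi]$ and $\psi_\xi(p^{-n})=\xi_n$.

Let $\W=W(\Cp^\flat)$ and $\W^+=W(\OO_{\Cp^\flat})$. The sets $p^N\W+[\varpi]\W^+$, $0<|\varpi|<1$, define the weak topology. For $x=\sum p^i[x_i]$ put $|x|_{(k)}=\sup_ip^{-i}|x_i|^{1/p^k}$, and let $\theta_k=\theta\circ\varphi^{-k}$ with Fontaine's map $\theta$. Where these are defined,
\begin{equation}\label{norms}
|\theta_k(x)|\le|x|_{(k)},\qquad|\varphi^{-1}x|_{(k)}=|x|_{(k+1)}\le|x|_{(k)}^{1/p}.
\end{equation}
On $\W\otimes T$ all this is applied to the coordinates in a basis of $T$.

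Let $\Gamma=\mathrm{Gal}(\Qp(\mu_{p^\infty})/\Qp)=\{\sigma_a:a\in\Zp^\times\}$, with torsion subgroup $\Delta$. Put $n_0=1$, or $n_0=2$ if $p=2$. For $n\ge n_0$ let $g_n=\sigma_{\exp(p^n)}$, let $\Gamma_n$ be the closed subgroup it generates, and put $z_n=g_n-1$ and $X=z_{n_0}$. We regard $\W$ as a $\Zp[[\Gamma]]$-algebra through
\[
\sigma_a\longmapsto[\xi]^{\log a}.
\]
This kills $\Delta$, embeds $\Zur[[X]]$ in $\W^+$ and sends $z_n$ to $\varphi^n(Z)$. On cohomology $X$ acts through $\Gamma$, and on $\W\otimes T$ it acts as a scalar. The characters $\delta$ of $\Gamma/\Delta$ form an open disc $\X$ with coordinate $X$.

Uniformisers correspond to geometric Frobenius elements, and $\Qp(1)$ has weight $1$. For a Weil-Deligne representation $W$ put $\gamma(W,\psi)=\epsilon(W,\psi)L(W^*(1))/L(W)$, the ring of integers having measure $1$. This factor does not depend on the monodromy operator. For its formal properties see \cite{Ta}.

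\section{Galois cohomology}

Let $\HIw(T)=\varprojlim\HH^1(\Qp(\mu_{p^m}),T)$, and let $D\subset\W\otimes T$ be the $(\varphi,\Gamma)$-module of $T$. We write $\Psi$ for the usual left inverse of $\varphi$. For $\varrho<1$ let $\A^\varrho$ be the ring of Laurent series over $\Zp$ which converge for $\varrho\le|Z|<1$. It is complete for the Gauss norm of radius $\varrho$. For a $(\varphi,\Gamma)$-module $M$ over a Robba ring, $M^I$ denotes the sections over $|Z|\in I$. All radii lie in $p^{\mathbb Q}$ and are sufficiently close to $1$. We use three known facts.

(G1) The complex $R\Gamma_{Iw}(T)$ is perfect and is represented by $D\xrightarrow{\Psi-1}D$ in degrees $1,2$. The modules $D^{\varphi=1}$ and $D/(\Psi-1)$ are finite over $\Zp$. There is an overconvergent basis $e_1,\dots,e_d$ of $D$, and $D^{\Psi=1}\subset D^\varrho:=\bigoplus\A^\varrho e_i$ \cite{CC1,CC2}.

(G2) Let $M$ have coefficients in an affinoid algebra, and let $C(M)$ be the Koszul complex of $\Psi-1$ and $g_{n_0}-1$ on $M_\Delta$, in degrees $0,1,2$. It is perfect, commutes with base change and is quasi-isomorphic to Herr's complex. If $M$ comes from $T$ and $\delta$ is the tautological character on an affinoid $U\subset\X$, then $C(M(\delta^{-1}))\simeq\OO(U)\otimes^LR\Gamma_{Iw}(T)$ \cite{KPX}.

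(G3) For compact $I$ we have $g_n\to1$ in the operator norm of $M^I$ \cite{KPX}.

Put $[y]_n=(1+Z)\varphi^n(y)$ and $Z_n=(1+Z)^{(\exp(p^n)-1)/p^n}g_n-1$. Then
\begin{equation}\label{bracket}
[y]_{n+1}=[\varphi y]_n,\quad z_n[y]_n=[Z_ny]_n,\quad
\big(M^{I^{1/p^n}}\big)^{\Psi=0}=\bigoplus_{\sigma\in\Gamma/\Gamma_n}\sigma[M^I]_n,
\end{equation}
and likewise for $D^\varrho$. By (G3), $Z_n$ tends to multiplication by $Z$ in operator norm. Set
\[
\A_n=\Zp[[X]]\otimes_{\Zp[[z_n]]}\{f(z_n):f\in\A^\varrho\},\qquad N_n=\big(D^{\varrho^{1/p^n}}\big)^{\Psi=0}.
\]

\begin{proposition}\label{integral}
Let $n$ be large.
\begin{enumerate}
\item $N_n$ is free over $\A_n[\Delta]$ with basis $[e_i]_n$. For $y=\sum f_ie_i\in D^\varrho$ we have $[y]_n=\sum f_{i,n}(z_n)[e_i]_n$, where $f_{i,n}\to f_i$ in $\A^\varrho$.
\item The map $1-\varphi$ identifies $\mathcal N(T):=\W\otimes_{\Zp[[\Gamma]]}\HIw(T)$ with $\W\otimes_{\A_n[\Delta]}N_n$. Moreover $\W\otimes^LR\Gamma_{Iw}(T)=\mathcal N(T)[-1]$, and $\mathcal N$ is an exact functor on finitely generated $\Zp$-representations.
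\end{enumerate}
\end{proposition}

\begin{proof}
If $\|Z_n-Z\|\le c\varrho$ with $c<1$, then $Z_n$ is invertible on $D^\varrho$ and $\|Z_n^j-Z^j\|\le c\varrho^j$ for all $j\in\mathbb Z$. So the map $\sum f_i(Z)e_i\mapsto\sum f_i(Z_n)e_i$ differs from the identity by an operator of norm at most $c$. Together with \eqref{bracket} this gives (1).

The $p$-adic completion $\A_\infty$ of $\Zp((X))$ is flat over $\Zp[[X]]$, and $\A_\infty\otimes\HH^2_{Iw}=0$. Hence $\A_\infty\otimes\HIw$ is exact, and it suffices to show that $\A_\infty\otimes\HIw(T)\to\A_\infty\otimes N_n$ is bijective modulo $p$. Modulo $p$ this map arises from $1-\varphi:(D/p)^{\Psi=1}\to(D/p)^{\Psi=0}$, whose kernel is finite, by inverting $X$. Both sides then have dimension $d|\Delta|$ over $\mathbb F_p((X))$, by the Euler characteristic formula and by (1).
\end{proof}

Now let $M$ be a $(\varphi,\Gamma)$-module over the Robba ring of $E$ with basis $e_1,\dots,e_d$. We obtain $M_\alpha$ from $M$ by multiplying $\varphi$ by $\alpha$, and we let $\alpha$ vary over a closed annulus $\mathrm{Sp}\,A\subset\mathbb G_m$.

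\begin{proposition}\label{analytic}
Let $J$ be a compact interval and $n$ large. Over the set $\mathrm{Sp}\,A\times\{|z_n|\in J\}$ the complex $C(M_\alpha(\delta^{-1}))$ has cohomology only in degree one. Through $1-\varphi\Psi$ this is the module of $\Gamma$-coinvariants of $M_\alpha(\delta^{-1})^{\Psi=0}$, taken over a fixed annulus $r_1\le|Z|<1$. It is free on the classes $[e_i]_n$, and
\[
\Big[\sum f_ie_i\Big]_n=\sum\big(f_i(z_n)+o(1)\big)[e_i]_n\qquad(n\to\infty).
\]
\end{proposition}

\begin{proof}
Write $r_j=r^{1/p^j}$, and choose $I=[r,r_c]$ with $J$ in its interior. We extend scalars to the functions on the given set and suppress $\alpha$. Call a module \emph{negligible} if $g_m-\delta(g_m)$ is bijective on it for some $m$. Then $g_{n_0}-\delta(g_{n_0})$ is bijective too. For a fixed compact $I'$ and large $n$, the module $M^{I'}$ is negligible by (G3), because $|z_n|\ge r$.

Since $\Psi$ is locally nilpotent on $M/M^{[r_1,1)}$, we may compute with the complex $\Psi-1$ on $M^{[r_1,1)}$. It maps onto $N=(M^{[r_1,1)})^{\Psi=0}$ by $1-\varphi\Psi$, with kernel $1-\varphi:M^{[r,1)}\to M^{[r_1,1)}$. The \v Cech resolution for the intervals $[r_j,r_{j+1}]$ shows that this kernel is quasi-isomorphic to $1-\varphi:M^{[r,r_1]}\to M^{[r_1,r_1]}$, whose terms are negligible. So only $N$ contributes.

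Cover $[r_1,1)$ by $I^{1/p^n}$ and the intervals $[r_m,r_{m+1}]$ with $m<n$ or $m\ge n+c$. By \eqref{bracket}, $g_m-1$ acts on $(M^{[r_m,r_{m+1}]})^{\Psi=0}$ as $Z_m$ acts on a sum of copies of $M^{[r,r_1]}$. Beyond a fixed $m_0$ we have $\|Z_m\|\le r_1$ and $\|Z_m^{-1}\|\le r^{-1}$. On the other hand $|z_m|>r_1$ for $m<n$, and $|z_m|<r$ for $m\ge n+c$. So these pieces and their boundary circles are negligible, and so are the finitely many pieces with $m\le m_0$.

There remains $I^{1/p^n}$. By \eqref{bracket} and Shapiro's lemma it contributes the complex given by $Z_n-z_n$ on $M^I$. The map $(y,(h_i))\mapsto(Z-z_n)y+\sum h_ie_i$, with $h_i$ functions on the base, is bijective, and its inverse is bounded independently of $n$. Replacing $Z$ by $Z_n$ perturbs it by $o(1)$. All assertions follow.
\end{proof}

\section{Comparison isomorphism}

Let $\Col_n:\mathcal N(T)\to\W\otimes T$ be the $\W$-linear isomorphism with $[e_i]_n\mapsto\varphi^n(e_i)$.

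\begin{proposition}\label{col}
The maps $\Col_n$ converge weakly to an isomorphism $\Col$. It is the only $\W$-linear map such that
\begin{equation}\label{char}
\varphi^{-n}\Col([y]_n)\longrightarrow y\quad\text{weakly, for all overconvergent }y\in D.
\end{equation}
It is natural in $T$, and it extends uniquely to a natural isomorphism on finitely generated $\Zp$-representations.
\end{proposition}

\begin{proof}
Apply Proposition \ref{integral}(1), with radius $\varrho^{1/p}$, to $[e_i]_{n+1}=[\varphi e_i]_n$. We get
\begin{equation}\label{Bn}
\Col_n=\varphi^n(B_n)\circ\Col_{n+1},
\end{equation}
where $B_n$ is a linear automorphism of $D^{\varrho^{1/p}}$ and $B_n\to1$. View $B_n$ as a matrix over $\W$ in a basis of $T$. The groups $1+M_d(p^N\W+[\varpi]\W^+)$ are stable under $\varphi$. Hence $Q_n=\prod_{j\ge n}\varphi^j(B_j)$ converges and $\varphi^{-n}(Q_n)\to1$. The limit $\Col=Q_n^{-1}\Col_n$ is an isomorphism, and \eqref{char} follows from Proposition \ref{integral}(1).

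For $f:T\to T'$ put $\Theta=\Col\circ\mathcal N(f)\circ\Col^{-1}-f$. Then $\varphi^{-n}(\Theta)\to0$ by \eqref{char}. This forces $\Theta=0$, because $|x|^{1/p^n}\to1$ for $x\neq0$ in $\Cp^\flat$. The same argument proves uniqueness. Finally, every finite representation is a quotient of a lattice, and two such presentations are dominated by their fibre product. So the last assertion follows from the exactness of $\mathcal N$.
\end{proof}

Let $U$ be a lattice on which inertia acts through a finite quotient. Its Sen operator is zero, so $\theta_k(D^\varrho)$ is fixed by $\Gamma_k$ for large $k$. Put
\[
\eta_m(a)=\xi_m^{\log a},\quad\tau_m=\sum_a\eta_m(a)^{-1}\xi_m^a,\quad
\lambda_m(w)=\sum_a\eta_m(a)^{-1}\theta_m(\sigma_aw),
\]
with $a$ running over $(\mathbb Z/p^m)^\times$. We write $y_m\rightsquigarrow c$, for $y_m\in\Cp\otimes U$ and $c=\sum p^i[c_i]\in\W\otimes U$, if
\[
\limsup_{m\to\infty}\Big\|y_m-\sum_{i<N}p^i\theta_m([c_i])\Big\|\le p^{-N}\qquad\text{for all }N.
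\]
The sequence $(y_m)$ determines $c$. Indeed, $|\theta_m([x])-\theta_m([x'])|\to1$ for $x\ne x'$.

\begin{proposition}\label{limit}
For overconvergent $w\in D(U)^{\Psi=0}$ we have $\tau_m^{-1}\lambda_m(w)\rightsquigarrow\Col(w)$.
\end{proposition}

\begin{proof}
Take $\varrho=|\xi_{k_0}-1|$ with $k_0$ large. Fix $j\geq1$, let $k=k_0+j$ and write $m=n+k$ with $n>k$. Then
\[
\lambda_m([e_i]_n)=\sum_a\eta_m(a)^{-1}\xi_m^a\,\theta_k(\sigma_ae_i).
\]
Replacing $a$ by $a(1+p^nb)$ multiplies the summand by $\xi_k^{(a-1)b}$. So only the $a\equiv1\bmod p^k$ contribute, both here and in $\tau_m$, and the sum equals $\tau_m\theta_k(e_i)$. Since $\lambda_m(\sigma_aw)=\eta_m(a)\lambda_m(w)$ and $\theta_m([\xi]^{\log a})=\eta_m(a)$, continuity gives
\[
\tau_m^{-1}\lambda_m(w)=\theta_m(\Col_n(w))\qquad(w\in N_n).
\]

Let $\Col(w)=\sum p^i[c_i]$ and $v_n=\varphi^{-n}(\Col_n(w)-\sum_{i<N}p^i[c_i])$. By \eqref{norms} and \eqref{Bn}, the numbers $a_n=|\varphi^{-n}\Col_n(w)|_{(k_0)}$ satisfy $a_{n+1}\le a_n^{1/p}$ for large $n$. Hence $|v_n|_{(k_0)}\le C$ for a constant $C$. The first $N$ Teichm\"uller coefficients of $v_n$ tend to $0$, because $\varphi^{-n}(Q_n)\to1$. Therefore
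\[
\limsup_n\|\theta_k(v_n)\|\le\sup_{i\ge N}p^{-i}(Cp^i)^{1/p^j}=p^{-N}(Cp^N)^{1/p^j}.
\]
Now let $j\to\infty$.
\end{proof}

\section{Determinant of the comparison isomorphism}

Let $M$ be a $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring of $E$. By the classification in rank one, $\det M$ has a basis $e_M$, unique up to $E^\times$, on which $\Gamma$ acts by a character and $\varphi$ by a constant $a_M$. Choose the $e_i$ with $e_1\wedge\dots\wedge e_d=e_M$. Let $\mathcal L_M$ be the line bundle $\det C(M_\alpha(\delta^{-1}))^{-1}$ on $\mathbb G_m\times\X$. By Proposition \ref{analytic},
\[
b_n=(a_M\alpha^d)^{-n}\,[e_1]_n\wedge\dots\wedge[e_d]_n
\]
is a basis of $\mathcal L_M$ over $\mathrm{Sp}\,A$ times the closed annulus between $S_n=\{|z_n|=\varrho\}$ and $S_{n+1}$. By \eqref{bracket} we have $b_{n+1}=(1+o(1))b_n$ on $S_{n+1}$.

Use $b_n$ to glue $\mathcal L_M$ inside $S_n$ to the trivial bundle outside $S_n$. The resulting line bundle on $\mathbb P^1_A$ is trivial at $\infty$, hence a power of $\OO(1)$. So there is a unique factorisation $b_n=b_n^+b_n^-$ in which $b_n^+$ is a basis inside $S_n$, and $b_n^-$ is a power of $X$ times a unit outside $S_n$ with value $1$ at $\infty$. The two factors of a function $1+o(1)$ are again $1+o(1)$. Thus $b_n^+$ converges on closed discs to a basis $b^+(M)$ of $\mathcal L_M$, and $b_n^-$ converges to
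\[
b^-(M)=X^\nu u,\qquad u\in A\langle X^{-1}\rangle^\times,\quad u(\infty)=1 .
\]
The limits depend only on $(M,e_M)$ and glue for varying $A$. By taking adapted bases one sees that they are multiplicative in short exact sequences.

Let $\nabla$ be the standard generator of the Lie algebra of $\Gamma$, and let $s=p^{-n}\log(1+z_n)$ be the weight of $\delta$. Consider a $(\varphi,\Gamma)$-submodule $M'$ with $tM\subset M'\subset M$. Let $Q$ be the corresponding quotient of the Sen module of $M$, of rank $l$ over $\Qp(\mu_{p^\infty})\otimes E$. Put $P(s)=\det(s-\nabla\,|\,Q)$ and $e_{M'}=t^le_M$.

\begin{lemma}\label{modif}
The inclusion sends $b^+(M')$ to $P(s)\,b^+(M)$, and $b^-(M')=b^-(M)$.
\end{lemma}

\begin{proof}
On $(M/M')_\alpha$ the map $\varphi-1$ is surjective with kernel $Q\otimes A$. So the cone of $C(M'_\alpha(\delta^{-1}))\to C(M_\alpha(\delta^{-1}))$ is the $\Gamma$-cohomology of $Q(\delta^{-1})$. Near a point $\delta_0$ only the generalised kernel of $\nabla$ on $Q(\delta_0^{-1})$ contributes. By Hilbert's Theorem 90 this kernel is $\Qp(\mu_{p^\infty})\otimes Q_0$, with $\Gamma$ unipotent on $Q_0$. The cone is then given by $\nabla-(s-s(\delta_0))$ on $Q_0$. Hence the meromorphic map $\mathcal L_{M'}\to\mathcal L_M$ is $P(s)$ times an isomorphism $j$.

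Choose $\varrho$ such that $t$ has no zero on $|Z|=\varrho$. Then $|s|\to\infty$ on $S_n$. By Proposition \ref{analytic} the inclusion sends $b_n(M')$ to
\[
p^{-nl}\log(1+z_n)^l\,(1+o(1))\,b_n(M)=P(s)\,(1+o(1))\,b_n(M).
\]
So $j(b_n(M'))=(1+o(1))b_n(M)$, and the uniqueness of the factorisation gives both claims.
\end{proof}

\begin{lemma}\label{minus}
$b^-(M)=1$.
\end{lemma}

\begin{proof}
Let $k=|\Delta|$, $Y=1+X$ and $c=\exp(-kp^{n_0})$. The module $t^kM$ is the twist of $M_{p^k}$ by the $k$-th power of the cyclotomic character. So $b_n(t^kM)$ arises from $b_n(M)$ by the substitution $(\alpha,Y)\mapsto(p^k\alpha,cY)$. By Lemma \ref{modif},
\[
b^-(\alpha,Y)=c^{-\nu}b^-(p^k\alpha,cY).
\]
Expand $b^-=Y^\nu(1+\sum_{j\ge1}\sum_ia_{ij}\alpha^iY^{-j})$ at $\infty$. Then $a_{ij}=p^{ki}c^{-j}a_{ij}$, so $a_{ij}=0$ and $b^-=Y^\nu$. As $Y/X$ is not a unit of $A\langle X^{-1}\rangle$, we get $\nu=0$.
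\end{proof}

Let $T$ be a lattice with $\OO$-action, and let $M$ be its module over the Robba ring. Take $e_M$ to be a basis of $D(\det T)$. It is then also a basis of $\Zur\otimes\det T$. We put $\alpha=1$.

\begin{proposition}\label{regular}
The section $b^+(M)$ is a basis of the line $\det_{\OO[[X]]}(\OO[[X]]\otimes^LR\Gamma_{Iw}(T))^{-1}$, and $\det\Col$ maps it to $e_M$.
\end{proposition}

\begin{proof}
By \eqref{char} we may define $\Col_n$ with a basis $e_i$ over $\OO\otimes\A^\varrho$ whose exterior product is $e_M$. Then $\det\Col_n(b_n)=e_M$. Let $\mathfrak b$ be a basis of the line in question and write $\mathfrak b=f_nb_n$. Then $\det\Col(\mathfrak b)=(\lim f_n)e_M$.

By Proposition \ref{integral}, $f_n$ is a quotient of bounded functions on $\{|z_n|\ge\varrho\}$ and has Gauss norm $1$ at the boundary. For $n'\ge n\gg0$ the function $f_{n'}$ is invertible between $S_{n'}$ and $S_{n'+1}$ by Proposition \ref{analytic}, and $f_{n'}/f_n$ is invertible there by \eqref{Bn}. So $f_n$ is invertible on $\{|z_n|\ge\varrho\}$.

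Thus $\mathfrak b/b_n^+=f_nb_n^-$ is a unit on $\X$ of norm $1$, that is, an element of $\OO[[X]]^\times$. It converges coefficientwise to $\mathfrak b/b^+$. By Lemma \ref{minus}, $b_n^-\to1$ $p$-adically. Hence $\lim f_n=\mathfrak b/b^+\in\OO[[X]]^\times$.
\end{proof}

We write $\varepsilon(M)\in\det C(M)^{-1}$ for the value of $b^+(M)$ at $\alpha=1$, $X=0$.

\section{Bloch-Kato exponential map}

Let $M$ be de Rham, with weights $k_1,\dots,k_d$, their sum $h$, and Weil-Deligne representation $W$. By Berger \cite{Be}, $M\mapsto(W,\mathrm{Fil}^\bullet\DdR(M))$ is an exact equivalence, and changing the filtration amounts to changing $M$ inside $M[1/t]$. We call $M$ \emph{generic} if neither $1$ nor $|\cdot|$ is a constituent of $W$. Then $\HH^0(M)=\HH^2(M)=0$, and
\[
0\to t_M\xrightarrow{\ \exp\ }\HH^1(M)\xrightarrow{\ \exp^*\ }\mathrm{Fil}^0\DdR(M)\to0
\]
is exact, where $t_M=\DdR(M)/\mathrm{Fil}^0$ \cite{Na1}. Splittings give an isomorphism $\HH^1(M)\cong\DdR(M)$, whose determinant $\vartheta$ is canonical.

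We recall the cocycles \cite{CC2,Na1}. Put $\z=p^{-n_0}(g_{n_0}-1)$. Classes are pairs $(x,y)$ in $M^\Delta$ with $(\varphi-1)x=\z y$. An element $x\in M^{\Psi=1}$ has the class
\[
\bar x=\tfrac{p-1}{p}\big(e_\Delta x,\ \z^{-1}(\varphi-1)e_\Delta x\big),
\]
where $e_\Delta$ is the idempotent of $\Delta$. For lattices this is the projection $\HIw(T)\to\HH^1(\Qp,T)$. Let $\iota_j=\varphi^{-j}$ be the localisation at $\xi_j-1$. Then $\exp^*(x,y)$ is the $\Gamma$-invariant part of $\iota_j(x)$ for large $j$. If $v\in M[1/t]^\Delta$ and $\iota_j(v)$ has the same polar part as $\mathbf d\in\DdR(M)$ for all large $j$, then $\exp(\mathbf d)=(\z v,(\varphi-1)v)$.

We first treat $T=U(1)$ with $U$ as in Section 3. For $x\in\HIw(T)$ and large $m$ let $x_{\eta_m}$ be its image in $\HH^1(\Qp,T\otimes E(\eta_m^{-1}))$. We drop the period $t^{-1}\otimes\xi$ and put
\[
\ell_m(x)=\tau_m^{-1}\exp^{-1}(x_{\eta_m})\in\Cp\otimes U .
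\]
Suppose that $T=\Ind_{L/\Qp}\mathrm T_p\mathcal F$ for a Lubin-Tate group $\mathcal F$ over $\Zp$, and that $x=(x_m)$ is a norm-coherent sequence of points over $L\otimes\Qp(\mu_{p^m})$. Then $\ell_m(x)$ is the resolvent of the introduction, multiplied by the unramified period of $\mathcal F$.

\begin{proposition}\label{log}
$\ell_m(x)\rightsquigarrow\Col(x)\otimes\xi^{-1}$.
\end{proposition}

\begin{proof}
The derivation $\partial=t^{-1}\nabla=(1+Z)d/dZ$ acts on $D(U)^\varrho$, and $\partial[y]_n=[y+p^n\partial y]_n$. So $w\mapsto\partial w\otimes\xi$ is a $\Gamma$-equivariant isomorphism $N_n(U)\to N_n(T)$ for large $n$. By \eqref{char} it commutes with $\Col$. Write $(1-\varphi)x=\partial w\otimes\xi=\nabla(t^{-1}w\otimes\xi)$. By Proposition \ref{limit} it suffices to show that $\mathbf d=\exp^{-1}(x_{\eta_m})$ equals $\lambda_m(w)$.

Work in the twist by $\eta_m^{-1}$ and put $\pr=e_\Delta\nabla/\z$. On smooth representations this is the projector onto the invariants. Comparing cocycles, we find a $v$ for $\mathbf d$ with
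\[
(1-\varphi)v=\tfrac{p-1}{p}\,\pr(t^{-1}w\otimes\xi).
\]
This equation shows that $v$ converges on the same annulus as $w$. On polar parts it reads
\[
\iota_j(v)-\iota_{j-1}(v)=(p-1)p^{j-1}\pr\,\theta_j(w).
\]
For $j<m$ the projector kills everything of level $j$, because $\eta_m$ has conductor $p^m$. For $j>m$ it kills $\theta_j(w)$, because $\Psi w=0$. Applying $\pr$ and summing over $j$ leaves only the term $j=m$, which is $\lambda_m(w)$.
\end{proof}

We return to a generic $M$. Put $F(k)=(-1)^{k-1}(k-1)!$ for $k\ge1$ and $F(k)=1/(-k)!$ for $k\le0$. Identify $e_M$ with $\iota_j(\varphi^je_M)$, and define $c(M)$ by
\begin{equation}\label{defc}
t^h\vartheta(\varepsilon(M))=\prod_iF(k_i)\cdot c(M)\,e_M .
\end{equation}
We map $c(M)\in\Qp(\mu_{p^\infty})\otimes E$ to $\Cp^\times$ by multiplication. It is multiplicative in exact sequences.

\begin{lemma}\label{filt}
$c(M)$ depends only on $W$.
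\end{lemma}

\begin{proof}
Two filtrations are split by a common basis. So it suffices to raise the weight $k$ of one basis vector $\mathbf d$ to $k+1$. This gives $M'\subset M$ with $b^+(M')=(s-k)b^+(M)$, by Lemma \ref{modif}. If $k\ne0$, then $\HH^1$ and $\vartheta$ are unchanged and $F(k+1)=-kF(k)$.

Let $k=0$. Then $\exp(\mathbf d)=(\z v,(\varphi-1)v)$ in $\HH^1(M')$, with $v\in M$. Extend this cocycle to a cocycle $y_1$ of $M'(\delta^{-1})$ near $s=0$, and complete it to a basis $y_1,\dots,y_d$ adapted to $\exp$ and $\exp^*$. In $M(\delta^{-1})$ subtract from $y_1$ the coboundary of $v$. The difference has the form $sy_1'$. Modulo $M'$ its first component is $-\z v=sv+O(s^2)$. So $\exp^*(y_1')\equiv\mathbf d$ modulo $\mathrm{Fil}^0\DdR(M')$ at $s=0$. Therefore $y_1\wedge\dots\wedge y_d$ for $M'$ and $s^{-1}y_1\wedge\dots\wedge y_d$ for $M$ have the same image under $\vartheta$. As $F(1)=F(0)$, the lemma follows.
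\end{proof}

\begin{lemma}\label{eprime}
There is a homomorphism $\epsilon'$ from the Grothendieck group of Weil representations of $\Qp$ over $\overline{\mathbb Q}_p$ to $\Cp^\times$ such that
\[
c(M)=\epsilon'(W)\,L(W)/L(W^*(1))
\]
for generic $M$, the monodromy being set to zero. It is trivial on unramified characters. For each $W$ there is $j\in\mathbb Z$ such that the unramified twists satisfy $\epsilon'(W_\alpha)=\alpha^j\epsilon'(W)$.
\end{lemma}

\begin{proof}
By multiplicativity and Lemma \ref{filt} we may take $W$ irreducible and all weights zero. If $W$ is ramified, every $M_\alpha$ is generic and $\exp^*$ is an isomorphism of vector bundles on $\mathbb G_m$. So $c(M_\alpha)$ is a unit on $\mathbb G_m$, hence a monomial.

Otherwise $M$ has a $\Gamma$-invariant basis $e$ with $\varphi e=\alpha e$. By continuity we may assume $\alpha\notin p^{\mathbb Z}$. Solve $(1-\alpha\varphi)y=1+Z$ on the open unit disc. Then $x=ye$ lies in $M^{\Psi=1}$ and defines a meromorphic section of $\mathcal L_M$ on $\X$ which equals every $b_n$. By Lemma \ref{minus} this section is $b^+$. Since $y(\xi_1-1)=\xi_1+\alpha/(1-\alpha)$, we find
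\[
c(M)=p^{-1}\alpha^{-1}\Tr_{\Qp(\mu_p)/\Qp}\,y(\xi_1-1)=\frac{1-p^{-1}\alpha^{-1}}{1-\alpha}.\qedhere
\]
\end{proof}

\section{Lubin-Tate characters}

Let $K/\Qp$ have degree $d$, uniformiser $\pi$ and $q=p^f$ residues, and let $E$ contain its conjugates. Put $\psi_K=\psi_\xi\circ\Tr_{K/\Qp}$. For a smooth character $\chi$ of $K^\times$ set
\[
R(\chi)=\epsilon'(\Ind_{K/\Qp}\chi)\big/\epsilon(\chi^{-1}|\cdot|,\psi_K),
\]
with Tate's abelian constant in the denominator. We shall show that $R$ is constant.

Let $\mathcal G$ be the Lubin-Tate group of $\pi$, with torsion tower $K_\infty=\bigcup K_m$. Let $v=(v_m)$ generate its Tate module, and let $t_K\in B_{dR}^+$ be the period of $v$. Characters of $\OO_K^\times$ are extended to $K^\times$ by $\pi\mapsto1$ and viewed as characters of $G_K$. Let $\kappa:\OO_K^\times\to E^\times$ be the inclusion. For $\chi$ of finite order on $\OO_K^\times$ and $k\geq1$ put
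\[
\delta=\chi\kappa^k,\qquad\chi_k(a)=\delta(a)a^{-k},\qquad V_\delta=\Ind_{K/\Qp}E(\delta).
\]
Then $V_\delta$ is de Rham with weights $k,0,\dots,0$ and $W=\Ind\,\chi_k$. It is generic for $k\ge2$.

The coset basis $\mathbf 1_\tau$ of $V_\delta$ is indexed by the embeddings $\tau$ of $K$. In $B_{dR}\otimes_EV_\delta$ the $\tau$-component of $\DdR(V_\delta)$ lies on the line through $\mathbf 1_\tau$. The components with $\tau\ne\mathrm{id}$ span $\mathrm{Fil}^0$, and the remaining one is spanned over $\overline{\mathbb Q}_p$ by $\mathbf d_\delta=t_K^{-k}\mathbf 1_{\mathrm{id}}$.

By Schneider and Teitelbaum \cite{ST}, a generator $v'$ of the Tate module of the dual of $\mathcal G$ gives a homomorphism $\exp(\Omega\log_{\mathcal G}Y)$ to $\hat{\mathbb G}_m$. Every function on the open disc is $\int_{\OO_K}\exp(a\Omega\log_{\mathcal G}Y)\,d\mu(a)$ for a locally $K$-analytic distribution $\mu$. Let $\psi'(a/\pi^m)$ be the value of the integrand at $Y=v_m$. This is a character of $K$ of conductor zero, so $\psi'(a)=\psi_K(\beta a)$ for some $\beta\in K^\times$. We show in the appendix that
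\begin{equation}\label{period}
\Omega\cdot\theta(t_K/t)=\beta .
\end{equation}

Let $u$ be a norm-coherent sequence of principal units of the $K_m$. Let $g_u$ be its Coleman series and $\mu_u$ the distribution of $\log g_u$, and put $\hat\mu_u(\delta)=\int_{\OO_K^\times}\delta\,d\mu_u$. A class in $\HH^1(K,E(\delta))$ restricts to a homomorphism on $G_{K_\infty}$. Let $l_u$ be the functional which evaluates it at the image of $u$ under the reciprocity map.

\begin{lemma}\label{kato}
For $k\ge2$, with a sign independent of $\delta$,
\[
l_u(\exp\mathbf d_\delta)=\pm\frac{\Omega^k}{(k-1)!}\,\gamma(\chi_k,\psi')\,\hat\mu_u(\delta).
\]
For given $\delta$ this is non-zero for some $u$.
\end{lemma}

\begin{proof}
Let $m\ge1$ be minimal such that $\chi$ factors through $(\OO_K/\pi^m)^\times$, and let $\partial=d/d\log_{\mathcal G}$. Kato's reciprocity law \cite[II, Thm.~2.1.7]{Ka} says that the Kummer class of $u$, twisted by $\kappa^{-k}$, has dual exponential $\pm\pi^{-mk}(\partial^k\log g_u)(v_m)/(k-1)!$ over $K_m$, in the basis given by $t_K^kt^{-1}$. Since $\exp$ and $\exp^*$ are adjoint,
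\begin{align*}
\pm(k-1)!\,l_u(\exp\mathbf d_\delta)&=\pi^{-mk}\sum_b\chi(b)^{-1}(\partial^k\log g_u)([b]v_m)\\
&=\Omega^k\pi^{-mk}\int_{\OO_K}a^k\sum_b\chi(b)^{-1}\psi'(ab/\pi^m)\,d\mu_u(a).
\end{align*}
If $\chi\ne1$, the inner sum vanishes unless $a$ is a unit, and then it equals $\pi^{mk}\gamma(\chi_k,\psi')\chi(a)$.

If $\chi=1$, the inner sum is $-1$ on units and $q-1$ on $\pi\OO_K$. The norm relation for $g_u$ gives $\int_{\pi\OO_K}a^kd\mu_u=q^{-1}\pi^k\int_{\OO_K}a^kd\mu_u$. So we obtain $\Omega^k\hat\mu_u(\delta)$ times $(1-\pi^{-k})/(1-\pi^k/q)=\gamma(\chi_k,\psi')$.

Finally, $\exp\mathbf d_\delta\neq0$, and restriction to $K_\infty$ is injective because $\delta\neq1$. The restricted class is equivariant, and $\mathrm{Gal}(K_\infty/K)$ acts trivially on the quotient of $\varprojlim K_m^\times$ by the units. So it does not vanish on all $u$.
\end{proof}

\begin{proposition}\label{const}
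$R(\chi)$ does not depend on $\chi$.
\end{proposition}

\begin{proof}
For a continuous character $\delta$ of $\OO_K^\times$ let $\varepsilon_\delta$ be the multiple of $\varepsilon(V_\delta)$ obtained by using $\bigwedge\mathbf 1_\tau$ in place of $e_M$. These elements are the values of one basis over $\Zur[[\OO_K^\times]]$. Indeed, form $\det\Col$ for the universal character over the rings $\Zp[(\OO_K/\pi^m)^\times]$, in compatible integral bases. Proposition \ref{regular}, applied to each character, shows that it is a power series in $X$ over $\Zur[(\OO_K/\pi^m)^\times]$. The constant terms are compatible in $m$. Their limit specialises correctly at every $\delta$, because $\Col$ is natural modulo $p^N$.

The locally $K$-analytic characters of $\OO_K^\times$ which are trivial on roots of unity form a smooth connected curve $\mathfrak Y$. Over $\Cp$ it is a finite quotient of the disc of \cite{ST}. Let $\delta$ vary over a connected affinoid $\mathrm{Sp}\,S\subset\mathfrak Y$. At each $\tau\ne\mathrm{id}$ the Sen weight vanishes identically. By Sen theory in families \cite{BeC}, $\HH^1(K,\Cp\hat\otimes_\tau S(\delta))$ is then $\HH^0(K,\Cp\hat\otimes_\tau S(\delta))$ times $\log\chi^{cyc}$. This gives $S$-linear maps
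\[
p_\tau:\HH^1(K,S(\delta))\to\Cp\hat\otimes S,
\]
which at de Rham points are the $\mathbf 1_\tau$-coordinates of $\theta\circ\exp^*$. The functional $l_u$ is also defined over $S$. Hence
\[
\Phi(\delta)=\Big(l_u\wedge\bigwedge_{\tau\ne\mathrm{id}}p_\tau\Big)(\varepsilon_\delta)
\]
is meromorphic on $\mathrm{Sp}\,S$ over $\Cp$.

At $\delta=\chi\kappa^k$ write $\varepsilon_\delta=y\cdot\exp\mathbf d_\delta\wedge\bigwedge y_\tau$ with $\exp^*y_\tau=w_\tau\mathbf 1_\tau$. Then $\Phi=y\,l_u(\exp\mathbf d_\delta)\prod\theta(w_\tau)$, while \eqref{defc} says that $y\,\theta(t/t_K)^k\prod\theta(w_\tau)=F(k)c(V_\delta)$. By Lemma \ref{kato} and \eqref{period},
\[
\Phi(\delta)=\pm(-\beta)^k\,c(V_\delta)\,\gamma(\chi_k,\psi')\,\hat\mu_u(\delta).
\]
The product $\gamma(\chi_k,\psi')\gamma(\chi_k^{-1}|\cdot|,\psi_K)$ is a constant multiple of $\chi_k(-\beta)$, and $L$-factors are inductive. Therefore
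\[
\Phi(\delta)=\mathrm{const}\cdot\delta(-\beta)\,\hat\mu_u(\delta)\,R(\chi_k).
\]
Choose $u$ with $\hat\mu_u\ne0$ on $\mathfrak Y$. Then $\chi\kappa^k\mapsto R(\chi_k)$ agrees with a meromorphic function at all but finitely many such points of $\mathrm{Sp}\,S$.

Fix $\chi$. The $k$ with $\chi\kappa^k\in\mathfrak Y$ form an arithmetic progression. Choose $\mathrm{Sp}\,S$ to contain all these points, and also those for the trivial character. By Lemma \ref{eprime} there is $j\in\mathbb Z$ such that an unramified twist with value $\alpha^f$ at $\pi$ multiplies $R(\chi)$ by $\alpha^j$. So $|R(\chi_k)|=|R(\chi)|\,|\pi|^{-kj/f}$.

Each point $\chi\kappa^k$ is a limit of such points with $k\to\infty$, so continuity forces $j=0$. Thus $R$ is invariant under unramified twists. The meromorphic function takes the value $R(\chi)$ infinitely often on $\mathrm{Sp}\,S$, so it is constant. The same holds for the trivial character, whence $R(\chi)=R(1)$.
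\end{proof}

\begin{corollary}\label{exist}
The local constants of Langlands and Deligne exist for all $p$-adic fields, and $c(M)=\gamma(W^*(1),\psi_\xi)$ for generic $M$.
\end{corollary}

\begin{proof}
Let $R_K$ be the constant value of $R$. By Lemma \ref{eprime} we have $R_{\Qp}=1$. For a Weil representation $W$ of $K$ put
\[
\epsilon(W,\psi_K)=R_K^{-\dim W}\epsilon'(\Ind_{K/\Qp}W^*(1)).
\]
This function is multiplicative, is inductive in degree zero and is Tate's constant on characters. These are the defining properties, and by Brauer induction they determine it.
\end{proof}

\section{Extensions with arbitrary ramification}

Let $L/K$ be a Galois extension of $p$-adic fields with group $G$, and put $\Lambda=\Zp[G]$ and $\tilde\Lambda=\Zur[G]$. Let $T$ be a stable lattice in a de Rham representation $V$ of $G_K$. Then $\mathbb T=\Ind_{L/\Qp}T$ is free over $\Lambda$. By \cite[Prop.~3.1.3]{FK}, and since $K_0(\Lambda[[X]])=K_0(\Lambda)$, we can choose an isomorphism over $\Lambda[[X]]$ between the inverse determinant of $R\Gamma_{Iw}(\mathbb T)$ and the determinant of $\mathbb T$.

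At $X=0$ this choice differs from the de Rham $\epsilon$-isomorphism of \cite[\S3.3]{FK} by an element $\tilde y=(\tilde y_\rho)_\rho$ of $K_1(\tilde\Lambda[1/p])$, with $\rho$ running over the irreducible representations of $G$. The conjecture $C^{na}_{ep}(L/K,V)$ says that $\tilde y$ comes from $K_1(\tilde\Lambda)$ \cite[Conj.~5.1]{IV}.

By naturality $\Col$ is $G$-equivariant. So it differs from the same choice by an element $\Pi\in K_1(\W[G])$. By Proposition \ref{regular} each $\mathrm{Det}_\rho(\Pi)$ is an invertible power series in $X$.

\begin{lemma}\label{unit}
There is $w\in\tilde\Lambda^\times$ with $\mathrm{Det}_\rho(w)=\mathrm{Det}_\rho(\Pi)|_{X=0}$ for all $\rho$.
\end{lemma}

\begin{proof}
As $\W[G]$ is semilocal, $\Pi$ is represented by a unit. Let $\mathfrak Z$ be the maximal order in the centre of $\Qp[G]$. The reduced norm induces a homomorphism between the Greenberg transforms of $(\Lambda/p^N)^\times$ and $(\mathfrak Z/p^N)^\times$. These are algebraic groups over $\mathbb F_p$, so the image is closed.

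The reduced norm of $\Pi$ is an $\OO_{\Cp^\flat}$-valued point of the target, and its generic point lies in the image. Hence so does its special point, which is the value at $X=0$. This proves the lemma up to an element of $1+p^N(\Zur\otimes\mathfrak Z)$. For large $N$ such an element is the reduced norm of a central unit of $\tilde\Lambda$, as one sees by extracting roots.
\end{proof}

\begin{lemma}\label{compare}
There is $g\in\pm G$ with $\tilde y_\rho=\mathrm{Det}_\rho(g\,\Pi)|_{X=0}$ for all $\rho$.
\end{lemma}

\begin{proof}
For generic $M$ the de Rham $\epsilon$-isomorphism is $\prod\Gamma^*(k_i)^{-1}\gamma(W,\psi_\xi)\,t^h\vartheta$, where $\Gamma^*(k)$ is the leading coefficient of the Gamma function at $k$. By \eqref{defc} and Corollary \ref{exist} it sends $\varepsilon(M)$ to
\begin{equation}\label{sign}
(-1)^{h+\dim t_M}\,(\det W)(-1)\;e_M .
\end{equation}

The same holds without genericity. Indeed, Nakamura \cite[\S\S3--4]{Na2} extends the de Rham $\epsilon$-isomorphism to all de Rham $(\varphi,\Gamma)$-modules, and shows that it is multiplicative in exact sequences and analytic in families of rank one. The constituents of $M$ with ramified $W$ stay generic under unramified twists, and the others have rank one. So the image of $\varepsilon(M_\alpha)$ is analytic in $\alpha$, and \eqref{sign} extends from the generic $\alpha$ to all $\alpha$.

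For the representation $\Ind_{K/\Qp}(V\otimes\rho^*)$ the sign in \eqref{sign} has the form $(\pm1)^{\dim\rho}\det\rho(g_0)$, where $g_0$ is a power of a lift of the Artin symbol of $-1$. Other sign conventions for $\exp$ and $\exp^*$ change only the first factor. Now apply Proposition \ref{regular}.
\end{proof}

We can now state the result in full.

\begin{theorem}[Main Theorem]\label{main}
There is a unique family of $\Zp[[\Gamma]]$-linear maps $\Col:\HIw(T)\to\W\otimes T$, natural in the lattice $T$, with the following property.
\begin{enumerate}
\item If $T=U(1)$ and inertia acts on $U$ through a finite quotient, then $\ell_m(x)\rightsquigarrow\Col(x)\otimes\xi^{-1}$ for all $x\in\HIw(T)$.
\end{enumerate}
This family also has the following properties.
\begin{enumerate}
\setcounter{enumi}{1}
\item For every $T$ it induces an isomorphism $\W\otimes_{\Zp[[\Gamma]]}\HIw(T)\cong\W\otimes T$.
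\item If $\OO$ acts on $T$, the determinant of this isomorphism, in integral bases of $\det R\Gamma_{Iw}(T)^{-1}$ and $\det T$, is a unit of $(\Zur\otimes\OO)[[X]]$.
\item If moreover $T[1/p]$ is de Rham and generic, of dimension $d$ over $E$, then for all $x_1,\dots,x_d\in\HIw(T)$
\[
t^h\vartheta(\bar x_1\wedge\dots\wedge\bar x_d)=\prod_iF(k_i)\cdot\gamma(W^*(1),\psi_\xi)\cdot\big(\Col\,x_1\wedge\dots\wedge\Col\,x_d\big)\big|_{X=0}.
\]
\item The conjecture $C^{na}_{ep}(L/K,V)$ holds for every Galois extension $L/K$ of $p$-adic fields and every de Rham representation $V$ of $G_K$. Up to $\pm G$, the unit $\tilde y$ is the value at $X=0$ of the reduced norm of $\Col$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1), (2) and (3) are Propositions \ref{log}, \ref{col} and \ref{regular}. Part (4) follows from Proposition \ref{regular}, \eqref{defc} and Corollary \ref{exist}. Part (5) follows from Lemmas \ref{unit} and \ref{compare}.

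For uniqueness, note that any natural family extends to finite representations as in Proposition \ref{col}. Each $T/p^N$ is a quotient of some $U(1)$ with $U$ a permutation lattice, and on such lattices (1) determines the map.
\end{proof}

\begin{remark}
For an Artin representation $U$ without invariants, (4) becomes
\[
\gamma(U^*,\psi_\xi)=\frac{\log\bar x_1\wedge\dots\wedge\log\bar x_d}{(\Col\,x_1\wedge\dots\wedge\Col\,x_d)|_{X=0}}
\]
for any $x_i\in\HIw(U(1))$ with independent images $\bar x_i$. By (1), the right side involves only logarithms of units and the abelian Gauss sums $\tau_m$.

Parts (1) and (2) also control each elementary divisor of the logarithm, and not only their product. Take $N=1$ in (1), applied to a finite set of generators. For every $c>0$ and all large $m$, the $\OO_{\Cp}$-span of $\ell_m(\HIw(U(1)))$ then lies between $p^{c}\OO_{\Cp}\otimes U$ and $p^{-c}\OO_{\Cp}\otimes U$.
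\end{remark}

\begin{remark}\label{poles}
One would like to put $X=0$ in (2) itself. This is impossible unless $G_{\Qp}$ acts on $T$ through an abelian quotient. Indeed, suppose that $\Col(\HIw(T))$ spans $\W^+\otimes T$. Its elements are fixed by the Galois group of $\Qp(\mu_{p^\infty})$. Reducing along $\W^+\to\Zur$, we see that the Galois group of $\Qp^{ab}$ acts trivially on $T$. So for non-abelian $T$ the matrix of $\Col$ has poles, although by (3) its determinant has none.
\end{remark}

\appendix

\section{Compatibility of periods}

We prove \eqref{period}, which is a form of the compatibility of Fontaine's period map with Cartier duality \cite{Fo}. Let $x=(x_n)$ lie in the Tate module of a $p$-divisible group over $\OO_K$, and let $\omega$ be an invariant form. The forms $x_n^*\omega$ in $\Omega^1_{\OO_{\overline K}/\OO_K}$ define an element $\int_x\omega$ of $\Cp(1)$. This is the $p$-adic period modulo $\mathrm{Fil}^2B_{dR}$ \cite{Fo,Cz2}. In particular $\int_\xi dY/Y=t$ on $\mathbb G_m$, and $\int_vd\log_{\mathcal G}=t_K$.

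Pull back $dY/Y$ along the Weil pairing $\mathcal G[p^n]\times\mathcal G^\vee[p^n]\to\mu_{p^n}$ and pass to the limit. For $a\in\OO_K$ the chain rule gives
\[
\langle av,v'\rangle=\int_{av}\mathrm{HT}(v')+\int_{v'}\mathrm{HT}(av),
\]
where $\mathrm{HT}$ denotes the Hodge-Tate maps. The left side is $\Tr_{K/\Qp}(\beta a)\,t$, by the definition of $\beta$. The first term on the right is $a\,\Omega\,t_K$, since $\mathrm{HT}(v')=\Omega\,d\log_{\mathcal G}$.

The second term factors through the cotangent space of $\mathcal G^\vee$, on which $\OO_K$ acts by the embeddings $\tau\ne\mathrm{id}$. So it is a linear combination of these $\tau(a)$. The embeddings are linearly independent, and comparing the coefficients of $a$ gives $\beta t=\Omega t_K$ in $\Cp(1)$.

\end{document}
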